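\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\Sym}{\mathrm{Sym}_n}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rigidity and non-solvability in the Janet dimension]{Generic submanifolds in high Janet dimensions are infinitesimally rigid, and their linearized embedding system is nowhere solvable}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $N=n(n+1)/2$, so that the isometric embedding system for $n$--manifolds in $\R^N$ is determined, and assume that $n\geq 91$. We show that the linearized system is not locally solvable at any immersion whose $3$--jet avoids a fixed algebraic hypersurface. We also show that a generic smooth immersion in $\R^N$ has only trivial infinitesimal bendings on every connected open subset. Finally, for large $r$, a generic metric of class $C^r$ has no local isometric immersion of class $C^s$ in $\R^N$ when $3s>2r+n+5$. So in these dimensions the Janet--Cartan theorem has no finitely differentiable version with a bounded loss of derivatives.
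\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec1}

This paper concerns the map that sends an immersion in Euclidean space to its induced metric, in the dimension where there are as many unknown functions as equations. To fix the setting, let $M$ be a compact smooth manifold of dimension $n$, possibly with boundary (a closed ball is the main example), and let
$$
N\,:=\,n(n+1)/2
$$
be the \emph{Janet dimension}. A map $f:M\to\R^N$ induces the tensor $g_{ij}=\partial_if\cdot\partial_jf$. The differential of $f\mapsto g$ is the operator
\begin{equation}\label{eL}
(L_fu)_{ij}\,=\,\partial_if\cdot\partial_ju+\partial_jf\cdot\partial_iu .
\end{equation}
The solutions of $L_fu=0$ are the \emph{infinitesimal bendings} of $f$. Those of the form $Sf+b$, with $S$ a constant skew-symmetric matrix and $b\in\R^N$, are called \emph{trivial}. Throughout, \emph{generic} means outside a meagre subset of the function space in question. Open subsets of $M$ are understood to be nonempty and disjoint from the boundary.

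Janet \cite{Ja} and Cartan \cite{Ca} proved that every real analytic metric has local analytic isometric embeddings in $\R^N$, as Schl\"afli had conjectured. For $n\geq 3$, the study of non-analytic metrics through the equation $L_fu=h$ was begun by Bryant, Griffiths and Yang \cite{BGY}. When $n=3$ or $4$, one can choose $f$ so that this equation is locally solvable with a fixed loss of derivatives, and the Nash--Moser theorem then gives isometric embeddings. This was done under conditions on the curvature in \cite{BGY}, \cite{GY}, \cite{NM}, \cite{CCSWY}, and for all smooth metrics in dimension four by Long \cite{Lo}. For $n\geq 5$ the characteristic variety of $L_f$ acquires singular points \cite{BGY}, \cite{HK}, and these works leave open whether $L_f$ is still locally solvable.

Our first result answers this question negatively for all large $n$.

\begin{theorem}\label{thmA}
Let $n\geq 91$. There is a nonzero polynomial $\Phi$ on the space of $3$--jets of maps $\R^n\to\R^N$ with the following properties.
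\begin{enumerate}
\item Let $\Omega\subset\R^n$ be open, and let $f:\Omega\to\R^N$ be a smooth map with $\Phi(j^3f)\neq0$ on a dense subset. Then, for a generic smooth symmetric tensor $h$ on $\Omega$, the equation $L_fu=h$ has no distribution solution on any open subset of $\Omega$.
\item For a generic smooth metric on a closed ball in $\R^n$, every smooth isometric immersion of an open subset in $\R^N$ satisfies the hypothesis of {\rm (1)}.
\end{enumerate}
\end{theorem}

By part (2), the obstruction cannot be avoided by a special choice of the immersion. The second result determines the kernel of $L_f$.

\begin{theorem}\label{thmB}
Let $n\geq 91$. A generic smooth map $f:M\to\R^N$ is an immersion with the following property: on every connected open subset of $M$, every infinitesimal bending of $f$ of class $C^3$ is trivial.
\end{theorem}

In lower codimension the system is overdetermined, and rigidity theorems for general submanifolds were obtained by Berger, Bryant and Griffiths \cite{BBG} from the algebra of the Gauss equations. Theorem \ref{thmB} cannot follow from a condition on a finite jet of $f$, because general analytic immersions in $\R^N$ have infinitely many independent local infinitesimal bendings (see Remark \ref{reman}). It is closer to the theorems of Nirenberg \cite{Ni} and Jacobowitz--Treves \cite{JT} on complex vector fields that annihilate only the constants.

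The third result is about the nonlinear equation.

\begin{theorem}\label{thmC}
Let $n\geq 91$. There is an integer $r_0=r_0(n)$ such that, for all integers $r\geq r_0$ and $s$ with
$$
3s\,>\,2r+n+5,
$$
a generic metric of class $C^r$ on $M$ admits no isometric immersion of class $C^s$ of any open subset in $\R^N$.
\end{theorem}

Thus about one third of the derivatives, at least, are lost in the Janet dimension. In Nash's theorem \cite{Na}, where the codimension is large, none are lost for $r\geq3$. For $n=2$ there are smooth metrics with no local isometric immersion in $\R^3$ \cite{Op}, \cite{LW} (see \cite{HL} for the earlier examples of low regularity), but there the failure occurs only at zeros of the curvature. In Theorem \ref{thmC} it occurs for generic metrics and at every point.

We make no claim about the existence of smooth local embeddings of \emph{smooth} metrics. For $n\geq5$ that problem is studied in work of Yang and Wang, which we know only through its citation in \cite{Lo}. We also do not claim that the bound $91$ or the ratio $2/3$ is optimal; see Remark \ref{remn}.

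The proofs locate an obstruction of Lewy's type \cite{Le}, \cite{Ho} inside the real system \eqref{eL}. In Section \ref{sec2} we attach model operators to the singular points of the characteristic variety, and we define \emph{Lewy covectors} by commutation relations among these operators. In Section \ref{sec3} we show that a Lewy covector carries Gaussian wave packets that solve the adjoint system to any order (Proposition \ref{propQ}). Section \ref{sec4} contains two topological lemmas. The first forces a real covector where the symbol has corank at least five, and the second finds four commuting model operators there. In Section \ref{sec5} we deduce that an arbitrarily small change of any $3$--jet creates a Lewy covector, so that general $3$--jets have many of them (Corollary \ref{corPhi}). The three theorems are proved in Section \ref{sec6}, by pairing the wave packets with perturbations concentrated near a point.

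\section{Stresses and model operators}\label{sec2}

This section describes the adjoint of $L_f$ and the first order behaviour of its symbol at a characteristic covector.

We work in an open subset of $\R^n$. Subscripts on maps denote partial derivatives, and repeated indices are summed. The dot product is extended complex bilinearly. Let $\Sym\cong\R^N$ be the space of real symmetric $n\times n$ matrices, and write $A(\xi,\eta)=\eta\cdot A\xi$ for $A\in\Sym$.

A smooth map $f$ to $\R^N$ will be called \emph{regular} at $x$ if it is an immersion at $x$ and the vectors $f_i(x)$, $f_{ij}(x)$ span $\R^N$. Assume that $f$ is regular near $0$. Let $\Gamma^k_{ij}$ be the Christoffel symbols of the induced metric, and put $\nabla_{ij}u=u_{ij}-\Gamma^k_{ij}u_k$. Then $\nabla_{ij}f$ is the second fundamental form, and $A\mapsto A^{ij}\nabla_{ij}f(x)$ maps $\Sym$ onto the normal space. So the kernels
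$$
\cA_x\,:=\,\{A\in\Sym\ \mid\ A^{ij}\nabla_{ij}f(x)=0\}
$$
form a smooth vector bundle of rank $n$. We write $\cA:=\cA_0$.

A \emph{stress} is a smooth compactly supported section $\sigma$ of the complexification of this bundle. Put
$$
(\dv\sigma)^k=\partial_j\sigma^{kj}+\Gamma^k_{ij}\sigma^{ij},\qquad
\langle h,\sigma\rangle=\int h_{ij}\sigma^{ij}\,dx .
$$
For $\R^N$--valued maps $u$ and $v$, integration by parts gives
\begin{equation}\label{eparts}
\langle L_vu,\sigma\rangle\,=\,-2\int u\cdot\big(\sigma^{ij}\nabla_{ij}v+(\dv\sigma)^kv_k\big)\,dx .
\end{equation}
In particular, for every distribution $u$,
\begin{equation}\label{eadj}
\langle L_fu,\sigma\rangle\,=\,-2\int (u\cdot f_k)\,(\dv\sigma)^k\,dx .
\end{equation}

The symbol of $\dv$ at a covector $\xi\neq0$ over the origin is the map $\cA\to\R^n$, $A\mapsto A\xi$. Its kernel and the orthogonal complement of its image are
$$
C_\xi=\{A\in\cA\mid A\xi=0\},\qquad
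K_\xi=\{\eta\in\R^n\mid A(\xi,\eta)=0\ \text{ for all }A\in\cA\}.
$$
They have the same dimension. For $\eta\in K_\xi$, the linear form $B\mapsto B(\xi,\eta)$ on $\Sym$ vanishes on $\cA$. Hence there is a unique normal vector $\nu_\eta$ at $0$ such that
$$
B(\xi,\eta)\,=\,\nu_\eta\cdot B^{ij}\nabla_{ij}f(0)\qquad\text{for all }B\in\Sym .
$$
The map $\eta\mapsto\nu_\eta$ is linear and injective.

Take $A\in C_\xi$ and $\eta\in K_\xi$. Extend $A$ to a section $A(x)\in\cA_x$, and let $w(A,\eta)\in\R^n$ be the gradient at $0$ of the function $A(x)(\xi,\eta)$. Differentiating the identity $A^{ij}(x)\nabla_{ij}f(x)=0$, we get
\begin{equation}\label{ew}
w(A,\eta)_l\,=\,-A^{ij}\,\nu_\eta\cdot\big(f_{ijl}-\Gamma^k_{ij}f_{kl}\big)(0).
\end{equation}
So $w(A,\eta)$ is independent of the extension, and it involves only the $3$--jet of $f$. The \emph{model operators} at $\xi$ are
\begin{equation}\label{emodel}
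\ell_{A,\eta}\,:=\,w(A,\eta)\cdot y+(A\eta)\cdot D,\qquad D=-i\,\partial/\partial y ,
\end{equation}
acting on functions of $y\in\R^n$. We extend this definition complex bilinearly in $(A,\eta)$. The formal adjoint of $\ell_{A,\eta}$ is then $\ell_{\bar A,\bar\eta}$. Commutators of model operators are scalars, because
\begin{equation}\label{ecomm}
[w\cdot y+v\cdot D,\ w'\cdot y+v'\cdot D]\,=\,i\,(w\cdot v'-v\cdot w').
\end{equation}

\begin{definition}\label{defL}
We call $\xi\neq0$ a \emph{Lewy covector} if $\dim C_\xi=2$ and there are $A\in C_\xi\otimes\C$ and $\eta\in K_\xi\otimes\C$ such that $Z=\ell_{A,\eta}$ and $W=\ell_{A,\bar\eta}$ satisfy
\begin{equation}\label{eCCR}
[Z,W]=[Z,W^*]=0,\qquad [Z,Z^*]=b_1>0,\qquad [W,W^*]=b_2>0,
\end{equation}
with $b_1/b_2$ irrational. The matrix $A$ is called a \emph{polarization} of $\xi$.
\end{definition}

The relations \eqref{eCCR} make $Z,W,Z^*,W^*$ linearly independent. Therefore $A,\bar A$ is a basis of $C_\xi\otimes\C$, and $\eta,\bar\eta$ is a basis of $K_\xi\otimes\C$. Replacing $\xi$ by $t\xi$, with $t>0$, multiplies $w$ and all commutators by $t$. So $t\xi$ is again a Lewy covector, with the same polarization.

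\section{Stresses concentrated at a Lewy covector}\label{sec3}

Here we construct stresses whose divergence is very small. The expansion in Hermite functions used below is the usual one for operators with double characteristics; compare \cite{Sj}.

\begin{lemma}\label{lemmodel}
Let $Z,W$ be complex linear combinations of the operators $y_j,D_j$ satisfying \eqref{eCCR}, with $b_1/b_2$ irrational. There is a function $G(y)=e^{iQy\cdot y/2}$, with $\operatorname{Im}Q$ positive definite, such that $ZG=WG=0$ and the map
$$
\cH^2\longrightarrow\cH^2,\qquad(\phi,\chi)\longmapsto(Z\phi+W^*\chi,\ W\phi+Z^*\chi)
$$
is surjective, where $\cH=\C[y]\,G$.
\end{lemma}

\begin{proof}
By completing a symplectic basis for the form \eqref{ecomm}, we find operators $a_1=Z$, $a_2=W$, $a_3,\ldots,a_n$ of the same kind with $[a_j,a_k]=0$ and $[a_j,a_k^*]=b_j\delta_{jk}$, where all $b_j>0$. A nonzero element $a$ of their span has $[a,a^*]>0$, so it is not a multiplication operator. Hence the span has a basis of the form $D_j-(Qy)_j$. Commutativity says that $Q$ is symmetric, and positivity says that $\operatorname{Im}Q>0$. All the $a_j$ annihilate the corresponding function $G$.

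The $a_j$ and $a_j^*$ span the same space as the $y_j$ and $D_j$. So $p\mapsto p(a_1^*,\ldots,a_n^*)G$ maps $\C[t_1,\ldots,t_n]$ onto $\cH$. Under this map $a_j^*$ corresponds to $t_j$, and $a_j$ to $b_j\partial_j$. It is therefore enough to solve
$$
b_1\partial_1\phi+t_2\chi=p_1,\qquad b_2\partial_2\phi+t_1\chi=p_2
$$
in polynomials. The operator $b_1t_1\partial_1-b_2t_2\partial_2$ multiplies the monomial $t^\alpha$ by $b_1\alpha_1-b_2\alpha_2$, which vanishes only if $\alpha_1=\alpha_2=0$. Consequently there is a polynomial $\phi$ with
$$
(b_1t_1\partial_1-b_2t_2\partial_2)\phi\,=\,t_1p_1-t_2p_2 .
$$
Then $t_1(p_1-b_1\partial_1\phi)=t_2(p_2-b_2\partial_2\phi)$. This polynomial is divisible by $t_1t_2$, and the quotient is the required $\chi$.
\end{proof}

\begin{proposition}\label{propQ}
Let $f$ be smooth and regular near $0$, and let $\xi$ be a Lewy covector with polarization $A$. For every integer $m\geq0$ and every neighbourhood of $0$, there are stresses
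$$
\sigma_\lambda(x)\,=\,e^{i\lambda\xi\cdot x}\,\Psi_\lambda(\lambda^{1/2}x),\qquad\lambda\geq1,
$$
supported in that neighbourhood, such that
\begin{enumerate}
\item the family $\Psi_\lambda$ is bounded in the Schwartz space, and $\Psi_\lambda(0)\to A$ as $\lambda\to\infty$;
\item $\|\dv\sigma_\lambda\|_{C^m}=O(\lambda^{-m})$.
\end{enumerate}
\end{proposition}

We call such a family a \emph{packet of order $m$} at $(\xi,A)$.

\begin{proof}
Choose smooth isomorphisms $\iota(x):\cA\to\cA_x$ with $\iota(0)=\mathrm{Id}$. Put $\eps=\lambda^{-1/2}$ and $x=\eps y$. For $\sigma=e^{i\lambda\xi\cdot x}\iota(x)z(y)$, where $z$ takes values in $\cA\otimes\C$, we have
$$
-i\eps^2e^{-i\lambda\xi\cdot x}(\dv\sigma)^k
\,=\,\big(\iota(\eps y)(\xi_j+\eps D_j)z\big)^{kj}+\eps^2\big(B(\eps y)z\big)^k
$$
with a smooth coefficient $B$. Call the right-hand side $P_\eps z$, and let $\sum\eps^jP_j$ be the Taylor series of $P_\eps$ in $\eps$. Each $P_j$ has polynomial coefficients, so it maps $\cH\otimes\cA$ to $\cH\otimes\R^n$, where $\cH$ is given by Lemma \ref{lemmodel}.

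We have $P_0z=z\xi$. Its kernel is $\cH\otimes C_\xi$, and its image consists of all $e$ with $\eta\cdot e=\bar\eta\cdot e=0$. For $c=\phi A+\chi\bar A$ in the kernel, \eqref{emodel} gives
\begin{equation}\label{eP1}
\eta\cdot P_1c=Z\phi+W^*\chi,\qquad\bar\eta\cdot P_1c=W\phi+Z^*\chi .
\end{equation}

Start with $z_0=GA$. By \eqref{eP1}, the element $P_1z_0$ lies in the image of $P_0$. So there is $z_1$ such that $P_\eps(z_0+\eps z_1)=O(\eps^2)$ as a formal series. Now suppose that $z$ is a polynomial in $\eps$, with coefficients in $\cH\otimes\cA$ and constant term $z_0$, such that
$$
P_\eps z=\eps^{j+1}e+O(\eps^{j+2})
$$
for some $j\geq1$. Add to $z$ the terms $\eps^jc+\eps^{j+1}z'$, with $c\in\cH\otimes C_\xi$. This creates no term of order $\eps^j$, and it replaces $e$ by $e+P_1c+P_0z'$. By \eqref{eP1} and Lemma \ref{lemmodel} we can choose $c$ so that $e+P_1c$ is in the image of $P_0$, and then $z'$ so that the sum is zero. By induction we reach $P_\eps z=O(\eps^{4m+2})$. Taylor's formula and the Gaussian decay show that this estimate holds uniformly, with all derivatives in $y$, for $\eps y$ in a small fixed ball.

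Finally set $\Psi_\lambda(y)=\beta(\eps y)\iota(\eps y)z(y)$, where $\beta$ is a cutoff function with small support, equal to $1$ near $0$. The cutoff produces exponentially small errors. Each derivative in $x$ costs at most a factor $\lambda$, so $\|\dv\sigma_\lambda\|_{C^m}=O(\lambda^{m+1}\eps^{4m+2})=O(\lambda^{-m})$. Statement (1) is clear, since $G(0)=1$.
\end{proof}

We shall test all packets against dilates of one fixed map. Take $\psi_0\in C_0^\infty(\R^n,\R)$ with nonzero integral, and put
$$
\psi=(\psi_0,\Delta\psi_0,\ldots,\Delta^{N-1}\psi_0),\qquad
\widehat\psi(\xi)=\int\psi(y)e^{i\xi\cdot y}\,dy ,
$$
where $\Delta$ is the Laplacian. We regard $\psi$ as a map to $\R^N$ or to $\Sym$, as needed. By the Vandermonde determinant,
\begin{equation}\label{espan}
\text{for every $\xi\neq0$, the vectors $\widehat\psi(t\xi)$, $t>0$, span $\C^N$.}
\end{equation}
Suppose that continuous functions $F_\lambda$ converge uniformly to $F$ near $0$, along a sequence $\lambda\to\infty$. The substitution $y=\lambda x$ and Proposition \ref{propQ}(1) give, along that sequence,
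\begin{equation}\label{elim}
\lambda^n\int F_\lambda(x)\,\psi(\lambda x)\otimes\sigma_\lambda(x)\,dx\ \longrightarrow\ F(0)\,\widehat\psi(\xi)\otimes A .
\end{equation}

\section{Two lemmas on real linear algebra}\label{sec4}

It is known that topology can force multiple characteristics on a real system; see \cite{La}, \cite{FRS}, \cite{BGY}. We need a version that holds for all large $n$. Its proof uses the Schur complexes of \cite{ABW} and the following theorem of Adams, Lax and Phillips \cite{ALP}. Write $d=2^{4a+b}d'$, with $d'$ odd and $0\leq b\leq3$. Then a linear space of real $d\times d$ matrices whose nonzero elements are all invertible has dimension at most $8a+2^b$. In particular, its dimension is at most $2\,v_2(2d)$, where $v_2$ is the $2$--adic valuation.

\begin{lemma}\label{lemcorank}
Let $E$ and $F$ be real vector spaces of dimension $n\geq91$, and let $\pi:\R^n\to\operatorname{Hom}(E,F)$ be linear. Then $\dim\ker\pi(\xi)\geq5$ for some $\xi\neq0$.
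\end{lemma}

\begin{proof}
Let $R$ be the irreducible real representation of the symmetric group $\mathfrak S_{25}$ given by the $5\times5$ square diagram. For a $\mathbb Z/2$--graded vector space $V$, put
$$
\mathbb S(V)=\operatorname{Hom}_{\mathfrak S_{25}}(R,\,V^{\otimes25}),
$$
where the group acts with the Koszul signs. Suppose that both graded pieces of $V$ have dimension $k$. By the Jacobi--Trudi formula \cite[Ch.~I]{Ma}, the dimension of $\mathbb S(V)$ is
$$
\delta(k)=\det\big(h_{5+j-i}(k)\big)_{1\leq i,j\leq5},\qquad\text{where }\ 
\sum_lh_l(k)\,t^l=\Big(\frac{1+t}{1-t}\Big)^k .
$$

Each $h_l(k)$ is a polynomial in $k$ with leading term $(2k)^l/l!$. So $\delta$ has degree $25$ and leading coefficient $2^{25}/H$, where
$$
H=2^2\,3^3\,4^4\,5^5\,6^4\,7^3\,8^2\,9
$$
is the product of the hook lengths. Let $m$ be an integer with $|m|\leq4$. For $l\geq1$, the number $h_l(m)$ is $(\pm1)^l$ times a polynomial in $l$ of degree less than $|m|$; it is zero if $m=0$. So at $k=m$ the above matrix has rank at most $|m|$, and $\delta$ vanishes to order at least $5-|m|$. These orders add up to $25$. Therefore
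\begin{equation}\label{edelta}
\delta(k)\,=\,\frac{2^{25}}{H}\prod_{|m|\leq4}(k-m)^{5-|m|}.
\end{equation}

Assume that the lemma fails. Let $V=E\oplus F$, with $E$ odd and $F$ even, and regard $\pi(\xi)$ as a differential on $V$. It induces an odd differential $d(\xi)$ on $\mathbb S(V)$, which is linear in $\xi$. By the K\"unneth formula, the cohomology of $d(\xi)$ is $\mathbb S(\ker\pi(\xi)\oplus\operatorname{coker}\pi(\xi))$. For $\xi\neq0$ this is zero, because $\delta(k)=0$ for $0\leq k\leq4$. Choose inner products on the two graded pieces of $\mathbb S(V)$. Then $d(\xi)+d(\xi)^t$ is an isomorphism from the even piece to the odd piece for every $\xi\neq0$. Both pieces have dimension $\delta(n)/2>0$, so the theorem quoted above gives $n\leq2\,v_2(\delta(n))$.

Let $L=\lfloor\log_2(n+4)\rfloor$. The sum of the exponents $5-|m|$ over a residue class modulo $2^j$ is at most $13$ for $j=1$, at most $7$ for $j=2$, and at most $5$ for $j\geq3$. Since $v_2(H)=20$, formula \eqref{edelta} yields
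$$
v_2(\delta(n))\,\leq\,5+13+7+5(L-2)\,=\,15+5L .
$$
Hence $n\leq30+10L$. This is false for $91\leq n\leq123$, where $L=6$. It is also false for $L\geq7$, where $n\geq2^L-4>30+10L$.
\end{proof}

\begin{lemma}\label{lemplanes}
Let $\omega$ be a skew-symmetric bilinear form on $E\otimes F$, where $E$ and $F$ are real vector spaces of dimension at least five. Then $\omega$ vanishes on $C\otimes K$ for some $2$--planes $C\subset E$ and $K\subset F$.
\end{lemma}

\begin{proof}
Passing to subspaces, take $E=\R^5$ and $F=\R^3$. Let $\gamma_1,\gamma_2$ be the tautological bundles on $\mathrm{Gr}_2(\R^5)\times\mathrm{Gr}_2(\R^3)$, with first Stiefel--Whitney classes $a,b$. The form $\omega$ defines a section of the rank six bundle $\bigwedge^2(\gamma_1\otimes\gamma_2)^*$. By the splitting principle, the top Stiefel--Whitney class of this bundle is
$$
a^2b^2(a+b)^2\,=\,a^4b^2 ;
$$
here we used that the second factor is $\R P^2$, so that $b^2\neq0$ and $b^3=0$. The only relation of degree four in the mod $2$ cohomology of $\mathrm{Gr}_2(\R^5)$ is $w_1^4+w_1^2w_2+w_2^2=0$. Thus $a^4\neq0$, and the section has a zero.
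\end{proof}

\section{Lewy covectors of a general jet}\label{sec5}

From now on $n\geq91$. In this section we show that a general $3$--jet has enough Lewy covectors for the planes $C_\xi$ to span $\cA$.

For subspaces $C\subset\Sym$ and $K\subset\R^n$, let $CK$ denote the span of the vectors $A\eta$, with $A\in C$ and $\eta\in K$. A regular $3$--jet at $0$ will be called \emph{good} if
\begin{enumerate}
\item[(a)] the quadratic forms in $\cA$ have no common zero in $\R^n\setminus\{0\}$;
\item[(b)] it has a Lewy covector $\xi$ with $b_1=\sqrt2\,b_2$;
\item[(c)] for this $\xi$, the space $C_\xi K_\xi$ has dimension four, and
$$
\{\theta\in\R^n\mid C_\xi\theta\subset C_\xi K_\xi\}\,=\,K_\xi\oplus\R\xi .
$$
\end{enumerate}
Note that (a) implies $\zeta\notin K_\zeta$ for every $\zeta\neq0$.

\begin{proposition}\label{propdense}
The good $3$--jets are dense in the space of all $3$--jets.
\end{proposition}

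\begin{proof}
It suffices to approximate a regular jet that satisfies (a) and for which $\cA$ contains no nonzero matrix of rank at most two. Indeed, such jets are dense: a common zero imposes $n$ conditions on $\cA$ and depends on $n-1$ parameters, while the matrices of rank at most two form a cone of dimension $2n-1\leq N-n$.

\emph{Step 1: commuting model operators.} Lemma \ref{lemcorank} gives $\xi\neq0$ with $\dim C_\xi=\dim K_\xi\geq5$. Apply Lemma \ref{lemplanes} to the real form $i[\ell_{A,\eta},\ell_{A',\eta'}]$ on $C_\xi\otimes K_\xi$. We obtain independent elements $A_1,A_2\in C_\xi$ and $\eta_1,\eta_2\in K_\xi$ such that the four operators
$$
\ell_{\alpha\beta}:=\ell_{A_\alpha,\eta_\beta}=w_{\alpha\beta}\cdot y+v_{\alpha\beta}\cdot D
$$
commute. Let $K$ be the span of $\eta_1,\eta_2$, and let $E=K\oplus\R\xi$.

\emph{Step 2: the target operators.} Choose four orthonormal vectors that are orthogonal to $E$ and to all $v_{\alpha\beta}$, $w_{\alpha\beta}$. Let $y_1,\ldots,y_4$ be the coordinates along them, and put $a_j=D_j-iy_j$. The operators
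$$
Z'=2^{1/4}(a_1+ia_2),\qquad W'=a_3+ia_4
$$
satisfy \eqref{eCCR} with $b_1=4\sqrt2$ and $b_2=4$. There are unique operators $\ell'_{\alpha\beta}=w'_{\alpha\beta}\cdot y+v'_{\alpha\beta}\cdot D$, with real vectors $w'_{\alpha\beta}$ and $v'_{\alpha\beta}$, such that
$$
Z'=\ell'_{11}-\ell'_{22}+i(\ell'_{21}+\ell'_{12}),\qquad
W'=\ell'_{11}+\ell'_{22}+i(\ell'_{21}-\ell'_{12}).
$$
The four vectors $v'_{\alpha\beta}$ are independent, and each $\ell'_{\alpha\beta}$ commutes with all four operators of Step 1. So, for $\eps\neq0$, the same two combinations of the operators
\begin{equation}\label{etarget}
\ell_{\alpha\beta}+\eps\,\ell'_{\alpha\beta}
\end{equation}
satisfy \eqref{eCCR} with $b_1=\sqrt2\,b_2$. We will realize \eqref{etarget} as the model operators of a jet that tends to the given one as $\eps\to0$.

\emph{Step 3: the second derivatives.} Since $v'_{\alpha\beta}\perp E$, there are symmetric matrices $\widetilde A_\alpha=A_\alpha+O(\eps)$, for $\alpha=1,2$, with
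$$
\widetilde A_\alpha\xi=0,\qquad\widetilde A_\alpha\eta_\beta=v_{\alpha\beta}+\eps v'_{\alpha\beta}.
$$
For small $\eps\neq0$ the last four vectors are independent. Let $V$ be the orthogonal projection of their span to $E^\perp$. The conditions just imposed leave free the diagonal blocks $B_\alpha:E^\perp\to E^\perp$ of $\widetilde A_\alpha$. We choose these blocks so that no nonzero $\theta\in E^\perp$ has both $B_1\theta$ and $B_2\theta$ in $V$. This requirement is Zariski open. It is met when $B_1$ is the identity and $B_2$ is a symmetric involution carrying $V$ into $V^\perp$, so it holds on a dense set.

Complete $A_1,A_2$ to a basis $A_1,\ldots,A_n$ of $\cA$. The vectors $A_3\xi,\ldots,A_n\xi$ lie in $K^\perp$. Choose $\widetilde A_\gamma=A_\gamma+O(\eps)$, for $\gamma\geq3$, so that the vectors $\widetilde A_\gamma\xi$ form a basis of $K^\perp$. Now compose the second fundamental form with an automorphism $\mathrm{Id}+O(\eps)$ of $\Sym$ that sends each $\widetilde A_\gamma$, $1\leq\gamma\leq n$, to $A_\gamma$. This gives a nearby regular $2$--jet whose space $\cA$ is spanned by the $\widetilde A_\gamma$. For the new jet, $C_\xi$ is spanned by $\widetilde A_1,\widetilde A_2$, and $K_\xi=K$. Condition (c) holds by the choice of $B_1,B_2$, and (a) holds because it is an open condition.

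\emph{Step 4: the third derivatives.} By \eqref{ew}, the four vectors $w(A_\alpha,\eta_\beta)$ depend affinely on the third derivatives of $f$. We claim that, for the original $2$--jet, this affine map is onto $(\R^n)^4$. The normal vectors $\nu_{\eta_1},\nu_{\eta_2}$ are independent, so the two symmetric tensors $\nu_{\eta_\beta}\cdot f_{ijl}$ can be prescribed arbitrarily. It remains to see that
$$
T\longmapsto(A_1^{ij}T_{ijl},\ A_2^{ij}T_{ijl})
$$
maps the symmetric $3$--tensors onto $(\R^n)^2$. Its transpose is the multiplication map $(l_1,l_2)\mapsto l_1A_1+l_2A_2$ from pairs of linear forms to cubic forms. The quadratic form $A_1$ has rank at least three, so it is irreducible, and it does not divide $A_2$. Hence the multiplication map is injective, which proves the claim.

The corresponding affine map for the new $2$--jet tends to this one as $\eps\to0$. So a change of the third derivatives that tends to zero achieves $w(\widetilde A_\alpha,\eta_\beta)=w_{\alpha\beta}+\eps w'_{\alpha\beta}$. The model operators are now \eqref{etarget}, and (b) holds with $A=\widetilde A_1+i\widetilde A_2$ and $\eta=\eta_1+i\eta_2$.
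\end{proof}

\begin{proposition}\label{propspan}
For a good $3$--jet, the planes $C_\zeta$ of all its Lewy covectors $\zeta$ span $\cA$.
\end{proposition}

\begin{proof}
Let $\cA'$ be their span, and let $\xi$ be as in (b) and (c). Near $\xi$, the set $\Sigma=\{\zeta\mid\dim C_\zeta=2\}$ is defined by the vanishing of a $2\times2$ Schur complement of the symbol. The differential of this complement at $\xi$ is $\theta\mapsto(\theta\cdot A_\alpha\eta_\beta)$, where $A_\alpha$ and $\eta_\beta$ are real bases of $C_\xi$ and $K_\xi$. By (c), the set $\Sigma$ is therefore a real analytic submanifold near $\xi$, with tangent space
$$
T=(C_\xi K_\xi)^\perp
$$
of dimension $n-4$. We replace $\Sigma$ by a small connected neighbourhood of $\xi$ in it. The bases $A_\alpha,\eta_\beta$ and the model operators extend analytically over $\Sigma$. Condition (c) holds all along $\Sigma$, by semicontinuity of rank.

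We first show that Lewy covectors are dense in $\Sigma$. The relations $[Z,W]=0$ and $[Z,W^*]=0$ say that $A$ and $\eta$ are isotropic for the real binary quadratic forms
$$
A\longmapsto i[\ell_{A,\eta_1},\ell_{A,\eta_2}],\qquad
\eta\longmapsto i[\ell_{A_1,\eta},\ell_{A_2,\eta}].
$$
At $\xi$ these forms are nonzero, because
$$
[Z+W^*,Z^*+W]=b_1-b_2\neq0,\qquad[Z+W,Z^*+W^*]=b_1+b_2\neq0 .
$$
They have non-real isotropic lines, so they are definite. Hence $A$ and $\eta$ extend analytically as isotropic vectors, and \eqref{eCCR} holds along $\Sigma$ after shrinking it. The analytic function $b_1/b_2$ is either the constant $\sqrt2$, or all its level sets have measure zero. In both cases it is irrational on a dense set. By continuity, $C_\zeta\subset\cA'$ for every $\zeta\in\Sigma$.

Take a curve $\zeta(t)$ in $\Sigma$ through $\xi$, with velocity $\theta\in T$, and a smooth curve $B(t)\in C_{\zeta(t)}$. Then $B'(0)\in\cA'$ and $B'(0)\xi=-B(0)\theta$. Thus $\cA'\xi\supset C_\xi T$. Condition (c) says that $C_\xi T=(K_\xi\oplus\R\xi)^\perp$. This space is the image under the symbol of the hyperplane
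$$
\cA(\xi):=\{B\in\cA\mid B(\xi,\xi)=0\}.
$$
As $\cA'$ contains the kernel $C_\xi$ of the symbol, it contains $\cA(\xi)$. In the same way it contains $\cA(\zeta)$ for all $\zeta\in\Sigma$.

If $\cA'\neq\cA$, all these hyperplanes coincide. Then every quadratic form in $\cA(\xi)$ vanishes on $\Sigma$, and differentiation gives $\cA(\xi)\xi\perp T$. The dimensions of these two spaces are $n-3$ and $n-4$, which is impossible for $n>7$.
\end{proof}

\begin{corollary}\label{corPhi}
There is a nonzero polynomial $\Phi$ on the space of $3$--jets such that every jet with $\Phi\neq0$ is good. For such a jet the planes $C_\xi$ of the Lewy covectors span $\cA$.
\end{corollary}

\begin{proof}
The set of good jets is semialgebraic by the Tarski--Seidenberg theorem; this is the reason for fixing the ratio in (b). By Proposition \ref{propdense} its complement has empty interior, so it lies in an algebraic hypersurface. The second statement is Proposition \ref{propspan}.
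\end{proof}

The next lemma shows that the immersions on which $\Phi$ vanishes identically induce only special metrics.

\begin{lemma}\label{lemTheta}
There are an integer $k\geq3$ and a nonzero polynomial $\Theta$ on the space of $k$--jets of symmetric tensors with the following property. If $f$ is of class $C^{k+1}$ and $\Phi(j^3f)=0$ on an open set, then the induced tensor $g$ satisfies $\Theta(j^kg)=0$ there.
\end{lemma}

\begin{proof}
Order the jet variables $\partial^\alpha f^a$ lexicographically by $(|\alpha|,a,\alpha)$; this order is compatible with differentiation. Put $\Phi_0=\Phi$, and let $\Phi_{m+1}$ be the derivative of $\Phi_m$ with respect to the highest variable occurring in it. This sequence ends with a nonzero constant. So every open set on which $\Phi(j^3f)$ vanishes contains a smaller one on which $\Phi_m(j^3f)=0$ and $\Phi_{m+1}(j^3f)\neq0$, for some $m$. There the $(k+1)$--jet of $f$ lies in the semialgebraic set
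$$
X_m=\{\Phi_{m+1}\neq0,\ \ \partial^\beta\Phi_m=0\ \text{ for }|\beta|\leq k-2\},
$$
where $\partial^\beta$ denotes total derivatives.

If $\partial^\alpha f^a$ is the highest variable of $\Phi_m$, then $\partial^{\alpha+\beta}f^a$ is the highest variable of $\partial^\beta\Phi_m$, and the partial derivative with respect to it is $\Phi_{m+1}$. Hence the equations of $X_m$ have independent differentials, and
$$
\dim X_m\,\leq\,N\binom{n+k+1}{n}-\binom{n+k-2}{n}.
$$
For large $k$ this is less than $N\binom{n+k}{n}$, the dimension of the space of $k$--jets of symmetric tensors. So the images of the finitely many $X_m$ under the polynomial map $j^{k+1}f\mapsto j^kg$ lie in a hypersurface $\Theta=0$. Thus $\Theta(j^kg)$ vanishes on a dense subset of the given open set, and by continuity on all of it.
\end{proof}

\section{Immersions in the Janet dimension}\label{sec6}

We now prove the three theorems, with $\Phi$ as in Corollary \ref{corPhi}. Fix a countable atlas of the interior of $M$. By a \emph{rational point} we mean a point with rational coordinates in one of these charts, taken together with that chart. When working at such a point we translate it to the origin.

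\begin{proof}[Proof of Theorem \ref{thmA}]
For (1), it is enough to fix a point where $\Phi(j^3f)\neq0$, say the origin, and to show that the tensors $h$ for which $L_fu=h$ is solvable near $0$ form a meagre set. One then lets the point run through a countable dense set.

Take a Lewy covector $\xi$ with polarization $A$. By \eqref{espan} we may rescale $\xi$ so that $\widehat\psi(\xi)\cdot A\neq0$. For each $m>n+1$, take a packet $\sigma_\lambda$ of order $3m$ supported in the ball of radius $1/m$, and put
$$
\tau_m=\lambda^{2m}\sigma_\lambda,\qquad h_m(x)=\lambda^{-m-1}\psi(\lambda x).
$$
By Proposition \ref{propQ}(2) and \eqref{elim}, we can choose $\lambda=\lambda_m$ so large that
$$
\|\dv\tau_m\|_{C^m}\leq1/m,\qquad\|h_m\|_{C^m}\leq1/m,\qquad|\langle h_m,\tau_m\rangle|\geq m .
$$
The last two inequalities show that the functionals $\langle\,\cdot\,,\tau_m\rangle$ are not equicontinuous on the Fr\'echet space of smooth symmetric tensors. By the Banach--Steinhaus theorem, the set of $h$ for which $\langle h,\tau_m\rangle$ is bounded is meagre. On the other hand, if $h=L_fu$ near $0$ for a distribution $u$, then $\langle h,\tau_m\rangle\to0$ by \eqref{eadj} and the first inequality.

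For (2), note that a generic smooth metric has $\Theta(j^kg)\neq0$ at all rational points, and apply Lemma \ref{lemTheta}.
\end{proof}

The main step towards Theorem \ref{thmB} is that the infinitesimal bendings of a generic immersion satisfy $n$ further equations in each component.

\begin{proposition}\label{propextra}
A generic smooth map $f:M\to\R^N$ is regular at every interior point, and its $3$--jet is good at every rational point. Moreover, every infinitesimal bending $u$ of class $C^3$, on any open subset, satisfies
\begin{equation}\label{eextra}
A^{ij}\nabla_{ij}u(x)=0\qquad\text{for all $x$ and all $A\in\cA_x$.}
\end{equation}
\end{proposition}

\begin{proof}
The non-regular $2$--jets form an algebraic set of codimension $n+1$, so a generic $f$ avoids them by Thom's transversality theorem. At a given rational point, the condition $\Phi(j^3f)\neq0$ defines an open dense set $\mathcal U$ of maps.

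Fix such a point, taken as the origin, and a closed coordinate ball $B$ of rational radius around it. For $f\in\mathcal U$, let $\mathcal D_fu$ be the linear map $A\mapsto A^{ij}\nabla_{ij}u(0)$ on $\cA$. For an integer $l$, let $\mathcal E_l$ be the set of $f\in\mathcal U$ for which there is $u\in C^{2,1}(B,\R^N)$ with
$$
L_fu=0,\qquad\|u\|_{C^{2,1}}\leq l,\qquad\|\mathcal D_fu\|\geq1 .
$$
This set is closed in $\mathcal U$ by the Arzel\`a--Ascoli theorem. It suffices to show that it has empty interior. Indeed, for $f$ outside all these countably many sets, \eqref{eextra} holds at the rational points of the domain of $u$, and hence everywhere by continuity.

Suppose that $f$ is an interior point of $\mathcal E_l$. Then, for some $q\geq3$, all smooth maps that are $C^q$--close to $f$ lie in $\mathcal E_l$. The maps
$$
\varphi_\lambda(x)=\lambda^{-q-1}\psi(\lambda x)
$$
tend to zero in $C^q$. So for large $\lambda$ there is a map $u_\lambda$ that satisfies the three conditions above for $f+\varphi_\lambda$. Fix a sequence $\lambda\to\infty$ along which $u_\lambda$ converges in $C^2(B)$ to a map $u$. Then $\|\mathcal D_fu\|\geq1$.

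Let $\xi$ be any Lewy covector of $f$ at $0$, with polarization $A$. Let $\sigma_\lambda$ be a packet for $f$ of order $m=q+n+2$, supported in the interior of $B$. Since \eqref{eL} is bilinear and symmetric in its two arguments, we have
$$
L_fu_\lambda+L_{u_\lambda}\varphi_\lambda=0 .
$$
Pair this identity with $\sigma_\lambda$. Using \eqref{eparts}, \eqref{eadj} and the bound on $u_\lambda$, we get
$$
\int\varphi_\lambda\cdot\sigma_\lambda^{ij}\nabla_{ij}u_\lambda\,dx\,=\,O(\lambda^{-m}).
$$
Multiply by $\lambda^{q+n+1}$ and apply \eqref{elim}. This gives $\widehat\psi(\xi)\cdot\mathcal D_fu(A)=0$. The same holds with $t\xi$ in place of $\xi$, for every $t>0$. So $\mathcal D_fu(A)=0$ by \eqref{espan}. As $u$ is real, $\mathcal D_fu$ vanishes on $C_\xi$. The map $u$ does not depend on $\xi$, and the planes $C_\xi$ span $\cA$ by Corollary \ref{corPhi}. Hence $\mathcal D_fu=0$, a contradiction.
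\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $f$ be as in Proposition \ref{propextra}. Let $u$ be an infinitesimal bending of class $C^3$ on a connected open set $U$, and let $\phi$ be one of its components. By \eqref{eextra}, the numbers $\phi_i,\phi_{ij}$ satisfy all the linear relations that hold among the vectors $f_i,f_{ij}$. These vectors span $\R^N$. So there is a unique map $\mu:U\to\R^N$, of class $C^1$, with
$$
\phi_i=\mu\cdot f_i,\qquad\phi_{ij}=\mu\cdot f_{ij}.
$$
Differentiating the first equation and comparing with the second, we find that $\mu_j\cdot f_i=0$ for all $i,j$.

Condition (a) of Section \ref{sec5} holds on an open dense subset $U'\subset U$. There the system \eqref{eextra} is overdetermined elliptic, so $\phi$ and $\mu$ are smooth. The map $\mu$ is itself an infinitesimal bending on $U'$. So is
$$
v\,=\,\phi\,e-(e\cdot f)\,\mu
$$
for every $e\in\R^N$, because $v_j\cdot f_i=\phi_j\,(e\cdot f_i)-\phi_i\,(e\cdot f_j)$ is skew-symmetric. Thus $\phi$, $e\cdot f$, $\mu$ and $v$ all satisfy \eqref{eextra} on $U'$. The Leibniz rule applied to $v$ leaves
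$$
A^{ij}\,(e\cdot f_i)\,\mu_j=0\qquad\text{for all $A\in\cA_x$ and $e\in\R^N$.}
$$
The vector $(e\cdot f_i)_i$ is arbitrary, so the gradient of each component of $\mu$ is annihilated by all $A\in\cA_x$. By (a) it is zero. Hence $d\mu=0$ on $U'$, and by continuity on $U$.

It follows that $u=Sf+b$ with constant $S$ and $b$. Put $S'=S+S^t$. The equation $L_fu=0$ reads $f_i\cdot S'f_j=0$. Its derivative shows that $f_i\cdot S'f_{jk}$ is skew-symmetric in $i,j$. Being symmetric in $j,k$, it vanishes. Therefore $S'f_i=0$, and differentiating once more gives $S'f_{ij}=0$. So $S'=0$, and $u$ is trivial.
\end{proof}

\begin{corollary}\label{corbend}
Let $f$ be as in Theorem \ref{thmB}, and let $U\subset M$ be open and connected. Let $F(t,\cdot):U\to\R^N$, for $|t|<1$, be a smooth family of immersions that all induce the same metric, with $F(0,\cdot)=f|_U$. If $F(t,x)$ is real analytic in $t$ for each $x$, then every $F(t,\cdot)$ is congruent to $f|_U$.
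\end{corollary}

\begin{proof}
Suppose that $F=f+t^mu+O(t^{m+1})$ with $m\geq1$. Then $L_fu=0$, so $u$ is trivial, and composing with a family of rigid motions removes the term $t^mu$. By induction, all derivatives of positive order of $|F(t,x)-F(t,x')|^2$ in $t$ vanish at $t=0$. By analyticity, these distances do not depend on $t$.
\end{proof}

\begin{remark}\label{reman}
The equation $L_fu=0$ is equivalent to a first order $n\times n$ system for the tangential part of $u$, namely the transpose of $\dv$. At a good jet this system has non-characteristic directions, since the Schur complement in the proof of Proposition \ref{propspan} is a submersion. If $f$ is analytic, the Cauchy--Kovalevskaya theorem gives local infinitesimal bendings depending on $n$ functions of $n-1$ variables. So the exceptional set in Theorem \ref{thmB} is dense.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmC}]
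Take $r_0=2k$, with $k$ as in Lemma \ref{lemTheta}. Then $r\geq k$ and $s\geq k+1\geq4$. Put $J=2(r+n+3)$.

Fix a rational point, taken as the origin. For an integer $l$, consider the $C^r$ metrics $g$ for which there are $\lambda>l$ and a smooth tensor $g'$ such that, on a fixed coordinate ball around $0$,
\begin{equation}\label{eapprox}
\|g'\|_{C^J}<\lambda,\qquad
\|g-g'-\lambda^{-r-1}\psi(\lambda x)\|_{C^0}<\lambda^{-J}.
\end{equation}
They form an open set. This set is dense, because smooth metrics are dense and $\lambda^{-r-1}\psi(\lambda x)\to0$ in $C^r$. Hence a generic $g$ has two properties at every rational point: $\Theta(j^kg)\neq0$, and \eqref{eapprox} holds along some sequence $\lambda\to\infty$.

Suppose that $f$ is a $C^s$ isometric immersion of an open subset for such a metric. By Lemma \ref{lemTheta} and continuity, $\Phi(j^3f)\neq0$ at some rational point, which we take as the origin. Let $p$ be the Taylor polynomial of $f$ of degree $s-1$. It has the same $3$--jet as $f$, so it has a Lewy covector $\xi$ with a polarization $A$. By \eqref{espan} we may assume that $\widehat\psi(\xi)\cdot A\neq0$. Let $\sigma_\lambda$ be a packet for the smooth map $p$, of order $r+n+2$ and with small support. We compute $\langle g,\sigma_\lambda\rangle$ in two ways.

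First, $J$ integrations by parts against $e^{i\lambda\xi\cdot x}$ give, for any smooth tensor $g'$,
\begin{equation}\label{esmooth}
\langle g',\sigma_\lambda\rangle=O\big(\lambda^{-J/2}\|g'\|_{C^J}\big).
\end{equation}
Combining this with \eqref{eapprox} and \eqref{elim}, we obtain along a sequence $\lambda\to\infty$
\begin{equation}\label{elower}
\lambda^{r+n+1}\langle g,\sigma_\lambda\rangle\ \longrightarrow\ \widehat\psi(\xi)\cdot A\,\neq\,0 .
\end{equation}

Second, write $f=p+R$, so that
$$
g_{ij}\,=\,p_i\cdot p_j+(L_pR)_{ij}+R_i\cdot R_j .
$$
The first two terms contribute $O(\lambda^{-r-n-2})$ to $\langle g,\sigma_\lambda\rangle$, by \eqref{esmooth} and \eqref{eadj} respectively. The derivatives of $R$ of order $a\leq s$ are $O(|x|^{s-a})$. So the derivatives of $R_i\cdot R_j$ of order $a\leq s-1$ are $O(|x|^{2s-2-a})$. After $s-1$ integrations by parts, the contribution of the last term is at most a constant times
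$$
\lambda^{-(s-1)}\sum_{a=0}^{s-1}\lambda^{(s-1-a)/2}\int|x|^{2s-2-a}\,\big|(\partial^{s-1-a}\Psi_\lambda)(\lambda^{1/2}x)\big|\,dx ,
$$
which is $O(\lambda^{-3(s-1)/2-n/2})$. The hypothesis $3s>2r+n+5$ says that
$$
3(s-1)/2+n/2\,>\,r+n+1 .
$$
Hence $\lambda^{r+n+1}\langle g,\sigma_\lambda\rangle\to0$, which contradicts \eqref{elower}.
\end{proof}

\begin{remark}\label{remn}
The bound $n\geq91$ is needed only in Lemma \ref{lemcorank}; the other steps work for $n\geq15$. By Giambelli's formula, the variety of $n\times n$ matrices of corank at least five has codimension $25$ and degree $\delta(n)/2^{25}$, with $\delta$ as in \eqref{edelta}. If this degree is odd and $n\geq26$, the variety has a nonzero real point in every real linear subspace of dimension $n$. Then the lemma holds, and so do the three theorems. This is the case for $n=27$, for example. We do not know the least $n$ for which they hold.
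\end{remark}

\end{document}
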